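\documentclass[12pt]{article}
\usepackage[a4paper,scale=.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Co}{\mathcal C}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Cr}{Cr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\title{Isoperimetry and Criticality in Site Percolation\\ on Plane Triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Benjamini and Schramm (1996) conjectured that site percolation on a bounded degree triangulation of the plane has critical probability $p_c\le 1/2$ whenever finite sets have boundaries of more than logarithmic size. We disprove this conjecture and find the exact isoperimetric dimension at which its conclusion becomes true. For every $d<2$ there is a counterexample of dimension at least $d$, whereas dimension at least $2$ implies $p_c\le1/2$. The second statement is obtained from colour symmetry and the randomized algorithm method. We also show that, under the original hypothesis, the supremum of $p_c$ over triangulations of maximal degree $\Delta$ is $1-\Theta(\Delta^{-1/2})$.
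\end{abstract}

\section{Introduction}

Site percolation on a triangulation is self-dual: a cluster of one colour can only be enclosed by a cycle of the other colour. This singles out the parameter $1/2$. We ask how much geometry is needed for the critical probability to be at most $1/2$ when the triangulation has no symmetries.

A \emph{plane triangulation} $T$ is an infinite simple graph drawn in $\R^2$ so that every face is a triangle and every compact set meets finitely many edges. Colour the vertices independently, blue with probability $q$ and red with probability $p=1-q$, and write $\P_q$ for the law. Let
\[
p_c(T):=\inf\{p:\P_{1-p}(\text{there is an infinite red cluster})>0\}.
\]
For a finite non-empty set $A$ of vertices, $\partial A$ is the set of vertices outside $A$ with a neighbour in $A$. The isoperimetric dimension is
\[
\Dim(T):=\sup\Big\{d\ge1:\inf_A |\partial A|/|A|^{1-1/d}>0\Big\}.
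\]

Benjamini and Schramm (1996) conjectured that $p_c(T)\le1/2$ whenever $T$ has bounded degree and
\begin{equation}\label{BS}
|\partial A|/\log|A|\to\infty\quad\text{as }|A|\to\infty .
\end{equation}
The conjecture is restated in Benjamini (2015) and in Georgakopoulos and Panagiotis (2018, Section 11). The latter authors proved its analogue for bond percolation, and obtained the bound $1-1/(\Delta-1)$ for site percolation with maximal degree $\Delta$.

Bounds under other hypotheses are also known. Kozma (2007) proved $p_c<1$ for planar graphs of polynomial growth and dimension greater than $1$. Triangulations of minimal degree $6$ have dimension at least $2$ (Angel, Benjamini and Horesh (2018)), and Haslegrave and Panagiotis (2019) showed that they satisfy $p_c\le2/3$. Peled (2020) bounded $p_c$ by a universal constant less than $1$ for transient triangulations of bounded degree.

Our first result gives the conjectured bound in dimension two. It applies, for example, to every bounded degree triangulation roughly isometric to $\R^2$.

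\begin{theorem}\label{th:pos}
If $T$ is a plane triangulation of bounded degree and $\Dim(T)\ge2$, then $p_c(T)\le1/2$.
\end{theorem}

This is deduced from a statement about finite graphs. A \emph{network} $G$ is a finite planar multigraph with two non-adjacent vertices $a,b$, called terminals. The other vertices are \emph{inner}. The network is a \emph{quad} if it stays planar when an edge $ab$ is added. An $a$--$b$ path is always self-avoiding, and it is called blue if its inner vertices are blue. Let $\phi_q(G)$ be the probability that a blue $a$--$b$ path exists.

\begin{prop}\label{prop:path}
For every $\Delta$ and $q\in(0,1/2)$ there are $r\in(1,2)$ and $C<\infty$ with the following property. If $G$ is a quad with inner degrees at most $\Delta$ and $\phi_q(G)\ge1/2$, then there is a random $a$--$b$ path $\pi$ in $G$ such that
\[
\sum_e \P(e\in\pi)^r\le C .
\]
\end{prop}

The point is that $r$ is strictly less than $2$. To obtain this we follow the scheme by which Ghosh and Roy (2018) identify the critical parameter of confetti percolation. The randomized algorithm method of Duminil-Copin, Raoufi and Tassion (2019) makes the transition sharp, and colour symmetry places it at $1/2$. Their argument relies on translation invariance, which we do not have. We instead run the algorithm in the rectangle tiling of a suitably chosen subgraph, and bound its revealment by an energy estimate.

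Ghosh and Roy also insert finer and finer structure, following Meester, Roy and Sarkar (1994), to show that covered area does not govern percolation. A multiscale insertion does the same for isoperimetry below dimension two.

\begin{theorem}\label{th:neg}
For every $d<2$ there is a plane triangulation $T$ of bounded degree with $\Dim(T)\ge d$ and $p_c(T)>1/2$. In particular, the conjecture of Benjamini and Schramm is false.
\end{theorem}

The degree bound in this example depends on $d$. Our last result shows what~\eqref{BS} does imply.

\begin{theorem}\label{th:deg}
Let $p^*(\Delta)$ be the supremum of $p_c(T)$ over plane triangulations which satisfy~\eqref{BS} and have degrees at most $\Delta$. For $\Delta\ge72$,
\[
1-\sqrt{18/\Delta}\ \le\ p^*(\Delta)\ \le\ 1-1/\sqrt{12\Delta}.
\]
\end{theorem}

Section~\ref{sec:aux} collects the tools. The three theorems are proved in Sections~\ref{sec:pos}--\ref{sec:deg}.

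\section{Auxiliary results}\label{sec:aux}

In a plane triangulation, the boundary of a finite connected set of vertices contains a cycle surrounding that set. This standard fact gives the following.

\medskip\noindent\textbf{Duality:} \textit{Red does not percolate if and only if, almost surely, every finite set lies strictly inside a blue cycle.}\medskip

\noindent For the forward implication, take a finite connected set $F$. The event that a blue cycle surrounds $F$ is independent of the colours in $F$, and it has probability one given that $F$ is red.

For a function $f$ on the vertices of a network, put $\En(f):=\sum_{uv}(f(u)-f(v))^2$, where the sum is over edges.

\begin{prop}\label{prop:energy}
If $G$ is a quad, $f(a)=0$ and $f(b)=1$, then $\phi_{1/2}(G)\le96\,\En(f)$.
\end{prop}

The proof rests on the colour switching of Smirnov (2001), in the loop form of Khristoforov and Smirnov (2021). Cardy's formula for Poisson--Voronoi percolation has been announced by OpenAI (2026). We have not compared our argument with that preprint, and we use Proposition~\ref{prop:energy} only as a tool.

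Let $K$ be a finite connected loopless cubic multigraph drawn on the sphere. Label the edges at each vertex $x$ counterclockwise as $e_i(x)$, $i\in\mathbb Z/3$. Colour the faces red or blue by fair coins. The edges separating different colours form a uniformly distributed even subgraph $\omega$. It is a union of disjoint cycles, which we call \emph{interfaces}.

If $x$ lies on an interface $\ell$, let $\iota(x)$ be the label of the edge at $x$ which is not in $\ell$. Write $x\sim y$ if $x$ and $y$ lie on the same interface $\ell$ and in the same component of $K-E(\ell)$. This is an equivalence relation on the vertices covered by $\omega$.

\begin{lemma}\label{lem:orth}
If the real numbers $\alpha(x,i)$ satisfy $\sum_i\alpha(x,i)=0$ for each $x$, then
\[
\E\sum_{\Gamma}\Big(\sum_{x\in\Gamma}\alpha(x,\iota(x))\Big)^2\le\frac23\sum_{x,i}\alpha(x,i)^2,
\]
where $\Gamma$ runs over the equivalence classes.
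\end{lemma}

\begin{proof}
Fix $x\ne y$. Let $n_{ij}$ be the number of even subgraphs for which $x\sim y$, $\iota(x)=i$ and $\iota(y)=j$. We count them according to the interface $\ell$ through $x$ and $y$. The remainder is an arbitrary even subgraph of $K-E(\ell)$.

If $x$ and $y$ are joined by a path in $K-E(\ell)$, symmetric difference with this path maps these even subgraphs bijectively to the subgraphs of $K-E(\ell)$ whose odd vertices are exactly $x$ and $y$. If they are not joined, no such subgraph exists. Now put $\ell$ back. We see that $n_{ij}$ counts the subgraphs of $K$ which consist of three internally disjoint $x$--$y$ paths and some disjoint cycles, with $e_i(x)$ and $e_j(y)$ on the same path.

On the sphere, the three paths have opposite cyclic orders at $x$ and at $y$. Hence $n_{ij}=n_{i+1,j-1}$. If $\tau$ is a primitive cube root of unity, the sum $\sum_{i,j}\tau^{i-j}n_{ij}$ is therefore unchanged by multiplication by $\tau^2$, and so it vanishes.

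Write $\alpha(x,i)=\operatorname{Re}(c_x\tau^i)$ with $c_x\in\mathbb C$, so that $\sum_i\alpha(x,i)^2=\frac32|c_x|^2$. The left side of the claimed inequality is at most
\[
\E\sum_\Gamma\Big|\sum_{x\in\Gamma}c_x\tau^{\iota(x)}\Big|^2 .
\]
On expanding the square, all terms with $x\ne y$ have mean zero. What remains is at most $\sum_x|c_x|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
We may assume that an $a$--$b$ path exists. Discard repeated edges and everything that lies on no $a$--$b$ path. Then $G+ab$ is $2$-connected, so its faces on the sphere are bounded by cycles.

We first triangulate at small cost. On each side of each edge $uv$ of $G$, attach a triangle whose new vertex has value $(f(u)+f(v))/2$. Repeat on the outer sides of the new edges, for $n$ rounds in all. The energy is now at most $3\En(f)$. Each original face has become a polygon with $O(2^n)$ sides, and along every side other than $ab$ the increment of $f$ is $O(2^{-n})$.

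Triangulate each polygon not adjacent to $ab$ by repeatedly cutting off a corner at which $f$ is maximal. The increment along the new chord is at most the larger of the two increments it replaces. The added energy is therefore $O(2^{-n})$. In the two polygons adjacent to $ab$, place new vertices $t$ and $t'$, joined to all the corners by \emph{spokes}. Let $K$ be the dual of the resulting loopless triangulation.

For a triangle $x$, let $\theta(x,i)$ be the counterclockwise increment of $f$ along the side dual to $e_i(x)$, except that $\theta=0$ on $ab$ and on the spokes. The two values belonging to an edge of $K$ cancel. The circulation $\sum_i\theta(x,i)$ vanishes unless $x$ contains $t$ or $t'$, and the circulations of the triangles at $t'$ add up to $\pm1$.

Define $\alpha=\theta$, except that each spoke of a triangle receives $-1/2$ times the value on the non-spoke side of that triangle. Lemma~\ref{lem:orth} applies, and
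\[
\sum_{x,i}\alpha(x,i)^2\le 9\En(f)+O(2^{-n}).
\]

With probability $\phi_{1/2}(G)/16$, there is a blue $a$--$b$ path in $G$, the vertices $a,b$ are blue, and $t,t'$ are red. On this event a blue cycle separates $t$ from $t'$. Let $\ell$ be the interface which bounds the red cluster of $t$ and separates it from $t'$. Its blue side contains the red vertex $t'$, so no triangle at $t'$ lies on $\ell$. These triangles thus lie in one component $K'$ of $K-E(\ell)$.

The vertices of $\ell$ have degree one in $K-E(\ell)$, so all edges of $K'$ are on the blue side of $\ell$. Let $\Gamma$ be the class consisting of the vertices of $K'$ on $\ell$. Then $K'\setminus\Gamma$ contains every triangle at $t'$ and none at $t$. Summing $\theta$ over both ends of all edges of $K'$ gives
\[
\sum_{x\in\Gamma}\theta(x,\iota(x))=-\sum_{x\in K'\setminus\Gamma}\sum_i\theta(x,i)=\pm1 .
\]
The sides appearing on the left have two blue endpoints. They are not spokes, so $\theta=\alpha$ on them. Lemma~\ref{lem:orth} yields $\phi_{1/2}(G)/16\le6\En(f)+O(2^{-n})$. Let $n\to\infty$.
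\end{proof}

We also need terminals which do not share a face. The division into arcs below is Zhang's argument, in the form used by Glazman, Harel and Zelesko (2025).

\begin{cor}\label{cor:ann}
If $G$ is any network, $f(a)=0$, $f(b)=1$ and $\En(f)\le1/200$, then $\phi_{1/2}(G)\le1-2^{-15}$.
\end{cor}

\begin{proof}
Suppose not. For a set $I$ of edges at $a$, let $\psi(I)$ be the probability that no blue $a$--$b$ path starts with an edge of $I$. A single edge has $\psi\ge1/2$, and Harris' inequality gives $\psi(I\cup J)\ge\psi(I)\psi(J)$.

Going round $a$, cut off successively three minimal arcs $I_1,I_2,I_3$ with $\psi\le1/8$. Each has $\psi>1/16$, so each cut multiplies $\psi$ of the remaining arc by at most $16$. The cuts are therefore possible, and the last remaining arc $I_4$ has $\psi\le1/8$. By colour symmetry, with probability at least $1/2$ there are blue $a$--$b$ paths starting in $I_1$ and $I_3$ and red ones starting in $I_2$ and $I_4$.

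Explore the blue clusters of $G-\{a,b\}$ attached to $I_1$, and let $W$ be the set of examined vertices. On the above event $W$ contains the interior of an $a$--$b$ path, so $G-W$ is a quad. Also, the red paths separate $I_1$ from $I_3$, so the blue path from $I_3$ avoids $W$. Given the exploration, the colours off $W$ are independent and fair. Proposition~\ref{prop:energy} now gives $1/2\le96/200$, a contradiction.
\end{proof}

Finally we quote two known results. The first is the inequality of O'Donnell, Saks, Schramm and Servedio (2005), combined with Russo's formula.

\begin{theorem}[OSSS inequality]\label{osss}
Let $E$ be an event which depends on finitely many vertices and is increasing in the blue set. Suppose that a randomized algorithm determines $E$ and, under $\P_q$, reveals each vertex with probability at most $\delta$. Then
\[
\P_q(E)(1-\P_q(E))\le\delta\,\frac{d}{dq}\P_q(E).
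\]
\end{theorem}

For the second, give the edges of a connected quad conductances $c_e>0$. Let $f$ minimize $\sum_{uv}c_{uv}(f(u)-f(v))^2$ subject to $f(a)=0$ and $f(b)=1$. The minimum $\Co$ is the effective conductance. Put $w_{uv}=|f(u)-f(v)|$, and orient the edges in the direction of increasing $f$.

\begin{theorem}[Brooks, Smith, Stone and Tutte (1940)]\label{bsst}
Suppose that all $w_e$ are positive. Then $[0,1]\times[0,\Co]$ is tiled by rectangles $S_e$, where $S_{uv}$ extends horizontally from $f(u)$ to $f(v)$ and has height $c_{uv}w_{uv}$. For each inner vertex $v$, the right sides of the tiles of its incoming edges form a segment $I_v$, and the left sides of the tiles of its outgoing edges form the same segment.
\end{theorem}

\section{Proof of Theorem~\ref{th:pos}}\label{sec:pos}

\begin{proof}[Proof of Theorem~\ref{th:pos} using Proposition~\ref{prop:path}]
Let the degrees be at most $\Delta$, and suppose that red does not percolate for some $q\in(0,1/2)$. Take $r$ from Proposition~\ref{prop:path}, choose $d\in(r,2)$, and put $\beta=1-1/d$. Fix a geodesic ray $\gamma=(v_0,v_1,\dots)$.

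For a finite set $S$ of triangles, let $\partial S$ be the set of edges lying in exactly one of them. We claim that
\begin{equation}\label{iso}
|\partial S\setminus\gamma|\ge\tfrac12|\partial S|\ge c|S|^\beta .
\end{equation}
The subgraph $\partial S$ is even, so it has an even number of edges between two consecutive spheres about $v_0$. At most one of these is in $\gamma$, which gives the first inequality. For the second, let $A$ be the set of vertices all of whose triangles are in $S$. The other vertices of triangles of $S$ are endpoints of edges of $\partial S$, and they include $\partial A$. Hence $|S|\le\Delta(|A|+2|\partial S|)\le C|\partial S|^{1/\beta}$.

Let $F$ be the ball of radius $n\ge1$ about $v_0$. The ray has no chords. A cycle avoiding $F$ surrounds $F$ exactly when an odd number of its edges meet $\gamma$ from the left. By duality there is therefore, almost surely, a blue path which leaves $\gamma\setminus F$ on the left, returns to it on the right, and avoids $F\cup\gamma$ in between. Choose a finite set $U$, disjoint from $F\cup\gamma$, which contains the interior of such a path with probability at least $1/2$.

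Take the graph induced on $U$, together with its edges to $\gamma\setminus F$. Redirect these edges to $a$ if they meet $\gamma$ from the left, and to $b$ otherwise. This is a quad with $\phi_q\ge1/2$. Let $\pi$ be the random path given by Proposition~\ref{prop:path}. A segment of $\gamma\setminus F$ closes $\pi$ into a cycle surrounding $F$.

Let $u(x)$ be the probability that the triangle $x$ is inside this cycle. Then $u$ has finite support, and the number $N$ of triangles with $u=1$ tends to infinity with $n$. The jump $|\nabla u(e)|$ across an edge $e\notin\gamma$ is at most $\P(e\in\pi)$.

Number the triangles in decreasing order of $u$, and let $k(e)$ be the smaller of the numbers of the two triangles at $e$. Put $S_t=\{u>t\}$ for $0<t<1$. If $e\in\partial S_t$, then $|S_t|\ge k(e)\vee N$. By~\eqref{iso} and H\"older's inequality with $r'=r/(r-1)$,
\[
c\le\int_0^1\frac{|\partial S_t\setminus\gamma|}{|S_t|^\beta}\,dt
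\le\sum_{e\notin\gamma}\frac{|\nabla u(e)|}{(k(e)\vee N)^{\beta}}
\le C^{1/r}\Big(3\sum_{k\ge1}(k\vee N)^{-\beta r'}\Big)^{1/r'} .
\]
Since $d>r$, we have $\beta r'>1$. The right side tends to $0$ as $n\to\infty$, a contradiction.
\end{proof}

For Proposition~\ref{prop:path} we need a sharp threshold which is uniform over a class of drawings. Distances in $\R^2$ are now in the supremum norm, and $B(y,t)$ is the closed ball of radius $t$.

Call a finite plane graph with polygonal edges \emph{$\Lambda$-regular} if its edges have diameter at most $1$ and
\[
\sum_{e:\ e\cap B(y,t)\ne\emptyset}\diam(e)^2\le\Lambda t^2\qquad\text{for all }y\in\R^2,\ t\ge1.
\]
Let $\Cr(y,s,t)$ be the event that the drawing contains an arc from $\partial B(y,s)$ to $\partial B(y,t)$ whose interior lies in the open annulus between them and contains no red vertex. This event depends only on the colours in that open annulus.

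\begin{lemma}\label{lem:sharp}
For each $\Lambda$ there are an integer $M\ge3$ and a constant $c>0$ such that, for every $\Lambda$-regular graph and all $y\in\R^2$, $n\ge1$ and $q\in(0,1/2)$,
\[
\P_q(\Cr(y,n,Mn))\le2^{15}\exp\big(-(\tfrac12-q)\,n^c/8\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:path} using Lemma~\ref{lem:sharp}]
We find a subgraph in whose tiling the small tiles occupy a polynomially small area. Its current flow will then have the required norm.

\medskip\noindent\emph{Step 1. The subgraph.}
Give the edges of $G$ algebraically independent conductances $c_e\in[1,2]$. Among the subnetworks $H$ which maximize
\[
\phi_q(H)+\frac1{4(1+\Co(H))},
\]
take one with the fewest edges, and discard its isolated vertices. Then $\phi_q(H)\ge1/4$, so $\Co:=\Co(H)\ge1/384$ by Proposition~\ref{prop:energy}. Every edge of $H$ lies on an $a$--$b$ path, since other edges affect neither $\phi_q$ nor $\Co$.

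By Kirchhoff's formula, the current in an edge $e$ is a positive multiple of a signed sum of distinct monomials in the conductances. There is one monomial for each spanning tree whose $a$--$b$ path uses $e$. So no current vanishes, and Theorem~\ref{bsst} applies to $H$.

Let $X$ be a set of edges. Using the potential of $H$ as a test function shows that $\Co(H-X)\le\Co-\sum_{e\in X}\area(S_e)$. Comparing $H$ with $H-X$, we obtain
\begin{equation}\label{extremal}
\sum_{e\in X}\area(S_e)\le4(1+\Co)^2\,\P_q(\text{some blue $a$--$b$ path of $H$ uses an edge of }X).
\end{equation}

We draw $H$ inside its tiling. Split each terminal into leaves, one for each incident edge, placed at the midpoint of the corresponding side of the tile. Put each inner vertex $v$ at the midpoint of $I_v$. Draw $e$ along the horizontal midline of $S_e$, diverting it straight to an inner endpoint $v$ when it comes very close to $I_v$.

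For any vertex $v$, the union $X_v$ of the tiles of its edges is connected and consists of at most $\Delta$ tiles. The edge $uv$ meets $S_{uv}$ and is contained in $X_u\cup X_v$.

\medskip\noindent\emph{Step 2. Fine and coarse squares.}
Take $M$ from Lemma~\ref{lem:sharp} with $\Lambda=256\Delta^2$, and let $L=2^{12}M$. A square of \emph{level} $i\ge0$ is a square $Q$ of the grid $L^{-i}\mathbb Z^2$. Its centre is $y_Q$. Let $k$ be a large integer. For $i\ge1$, call $Q$ \emph{fine} if every tile meeting $B(y_Q,3ML^{-i})$ has width at most $L^{-i-k}$, and \emph{coarse} otherwise. Put
\[
E_Q:=\Cr(y_Q,2L^{-i},2ML^{-i}).
\]

Suppose that $Q$ is fine, and consider the edges $uv$ meeting $B(y_Q,2ML^{-i})$. Each $X_u\cup X_v$ is a connected union of at most $2\Delta$ tiles. If $4\Delta L^{-k}\le1$, then following a chain of these tiles shows that all of them have width at most $L^{-i-k}$. Hence $\diam(X_u\cup X_v)\le\delta:=4\Delta L^{-i-k}$. By Cauchy--Schwarz,
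\[
\diam(uv)^2\le8\Delta\,\area(X_u\cup X_v).
\]
Each tile is counted here by at most $2\Delta$ edges. For $t\ge\delta$, the tiles counted by edges meeting $B(y,t)$ lie in $B(y,2t)$. So these edges form a $\Lambda$-regular graph after scaling by $1/\delta$.

By Lemma~\ref{lem:sharp} with $n=L^k/(2\Delta)$, we can fix $k=k(\Delta,q)$ so that
\begin{equation}\label{fine}
\P_q(E_Q)\le L^{-6}\qquad\text{for every fine square }Q.
\end{equation}

\medskip\noindent\emph{Step 3. The area of the small tiles.}
Let $Y_j$ be the union of the tiles of width at most $L^{-j}$. We claim that, for some $\lambda=\lambda(\Delta,q)<1$ and all $j\ge1$,
\begin{equation}\label{small}
\area(Y_{j+k})\le6(1+\Co)^3\lambda^j .
\end{equation}
For a point $z$ off the grid lines, let $Q_i$ be its square of level $i$. Call $i\ge1$ \emph{marginal} for $z$ if $B(y_{Q_i},4ML^{-i})\not\subset Q_{i-1}$. Among the levels $1,\dots,j$, at least one of the following holds:
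\begin{itemize}
\item[(i)] at least $j/2$ are fine;
\item[(ii)] at least $j/4$ are marginal;
\item[(iii)] at least $j/4$ are coarse and not marginal.
\end{itemize}
We bound the corresponding three parts of $Y_{j+k}$. The last two bounds are a mean porosity argument in the spirit of Koskela and Rohde (1997).

For (i), fix a square $Q_j$ with this property. Suppose that a blue $a$--$b$ path uses an edge whose tile meets $Q_j$ and has width at most $L^{-j-k}$. The path visits $B(y_{Q_i},2L^{-i})$ for each $1\le i\le j$, and its horizontal extent is $1$. So all the events $E_{Q_i}$ occur. Their annuli are disjoint, and by~\eqref{fine} the probability is at most $L^{-3j}$. There are at most $(1+\Co)L^{2j}$ choices of $Q_j$. By~\eqref{extremal}, this part has area at most $4(1+\Co)^3L^{-j}$.

For (ii), let $z$ be uniform in a square of level $0$. The levels are marginal independently, each with probability at most $16M/L=2^{-8}$. So (ii) has probability at most $2^j2^{-8j/4}=2^{-j}$.

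For (iii), say that a square of level $i-1$ has a \emph{hole} if it contains a square of level $i+k+1$ lying in the interior of a tile of width greater than $L^{-i-k}$. Fix one hole in each such square. If $i$ is coarse and not marginal, then $Q_{i-1}$ has a hole. Points of $Y_{j+k}$ avoid all holes with $i\le j$.

Again let $z$ be uniform in a square of level $0$, and reveal $Q_1,Q_2,\dots$ in turn. Greedily select indices $i\le j$ for which $Q_{i-1}$ has a hole, with gaps at least $k+2$. At each selection, the outcomes of earlier selections are already known, and $z$ falls in the new hole with conditional probability $L^{-2k-4}$. Hence $z$ lies in $Y_{j+k}$ and satisfies (iii) with probability at most $(1-L^{-2k-4})^{j/(4k+8)}$.

The tiling is covered by at most $1+\Co$ squares of level $0$. This proves~\eqref{small}.

\medskip\noindent\emph{Step 4. The random path.}
We also have $\area(Y_{j+k})\le\Co$. A weighted geometric mean of this bound and~\eqref{small} gives
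\[
\area(Y_{j+k})\le2(1+\Co)^{3/2}\lambda^{j/4}.
\]
Choose $r\in[3/2,2)$ with $L^{2-r}\lambda^{1/4}<1$. Then
\[
\sum_e w_e^r\le\sum_{j\ge0}L^{(j+1)(2-r)}\area(Y_j)\le C(\Delta,q)\,(1+\Co)^{3/2}.
\]
The unit current flow $c_ew_e/\Co$ is acyclic. Follow it from $a$, choosing each outgoing edge with probability proportional to its flow. This gives a random $a$--$b$ path with $\P(e\in\pi)=c_ew_e/\Co\le2w_e/\Co$. Since $r\ge3/2$ and $\Co\ge1/384$, the sum $\sum_e\P(e\in\pi)^r$ is bounded in terms of $\Delta$ and $q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sharp}]
Let $s\ge1$. Collapse $B(y,s)$ to a point $a$, and the closed exterior of $B(y,Ms)$ to a point $b$. Follow each edge from a vertex in the open annulus until it reaches another vertex, or $a$, or $b$. This gives a network in which a blue $a$--$b$ path exists exactly when $\Cr(y,s,Ms)$ occurs. Each original edge gives at most two edges of the network.

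Take $f(z)=\log(\|z-y\|/s)/\log M$. Grouping the edges by dyadic distance from $y$, we get
\[
\En(f)\le\sum_{0\le i\le\log_2M}\frac{2\Lambda(2^{i+1}s)^2}{(2^is\log M)^2}\le\frac{8\Lambda(1+\log_2M)}{(\log M)^2}.
\]
Fix $M$ so that this is at most $1/200$. By Corollary~\ref{cor:ann},
\begin{equation}\label{annulus}
\P_{1/2}(\Cr(y,s,Ms))\le1-2^{-15}.
\end{equation}
Disjoint annuli are independent. So there is $c\in(0,1/2)$ such that
\begin{equation}\label{arm}
\P_q(\Cr(z,1,\rho))\le2\rho^{-c}\qquad\text{for all }z\in\R^2,\ \rho>1,\ q\le1/2.
\end{equation}

Let $E=\Cr(y,n,Mn)$ and use the following algorithm. Choose $t$ uniformly in $(n,2n)$. Reveal the endpoints of all edges meeting $\partial B(y,t)$. Then keep revealing the neighbours of revealed blue vertices until none are left. Every crossing arc meets $\partial B(y,t)$, so this determines $E$.

If a vertex $v$ at distance $\rho>1$ from $\partial B(y,t)$ is revealed, then $\Cr(v,1,\rho)$ occurs. Averaging~\eqref{arm} over $t$, each vertex is revealed with probability at most
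\[
\frac2n\int_0^n2\rho^{-c}\,d\rho\le8n^{-c}.
\]
We may assume that $E$ is non-empty. Theorem~\ref{osss} gives
\[
\frac d{dq}\log\frac{\P_q(E)}{1-\P_q(E)}\ge\frac{n^c}8\qquad\text{for }0<q\le1/2.
\]
Integrate from $q$ to $1/2$ and use~\eqref{annulus}.
\end{proof}

\section{Proof of Theorem~\ref{th:neg}}\label{sec:neg}

We substitute a network into itself, as in Moore and Shannon (1956), and fill the faces with discs which create no shortcuts.

A \emph{pattern} is a $2$-connected plane network $H$ with $a,b$ on its outer cycle. Its edges are either \emph{plain} or \emph{marked}, and for some integer $L\ge2$ we require that:
\begin{itemize}
\item[(a)] the plain edges form a forest and include all edges at $a$ and $b$;
\item[(b)] every $a$--$b$ path has at least $L$ marked edges, and the two $a$--$b$ paths along the outer cycle have exactly $L$;
\item[(c)] the number $N$ of marked edges exceeds $L^2$, and some marked edge $e_0$ is not on the outer cycle.
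\end{itemize}
Colour the inner vertices blue with probability $q$, and keep each marked edge with probability $x$, all independently. Let $h(q,x)$ be the probability that a blue $a$--$b$ path remains. The \emph{load} of an inner vertex is its degree, with each marked edge counted $\max(\deg a,\deg b)$ times.

\begin{lemma}\label{lem:sub}
Suppose that $h(q,x)\ge x$ for some $0<x\le q$, and put $D=\log N/\log L$. Then there is a plane triangulation $T$, with degrees at most three times the maximal load, such that
\[
p_c(T)\ge1-q\qquad\text{and}\qquad \inf_A|\partial A|/|A|^{1/D}>0 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:neg} using Lemma~\ref{lem:sub}]
Take the rhombus $\{0,\dots,L\}^2$ of the triangular lattice. It has at most $4L^2$ edges. Join $a$ to all vertices of its left side and $b$ to all vertices of its right side by plain edges. Replace each lattice edge by
\[
m=\big\lceil\log(48L^2)/\log(3/2)\big\rceil
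\]
parallel marked edges. This is a pattern, with $N\le4L^2m$.

By colour symmetry, the rhombus has a blue left--right crossing with probability $1/2$ when $q=1/2$. By continuity there is $q\in(1/3,1/2)$ for which this probability is at least $5/12$. Then
\[
h(q,1/3)\ge\tfrac5{12}-4L^2(2/3)^m\ge\tfrac13 .
\]
Lemma~\ref{lem:sub} gives a triangulation of bounded degree with $p_c\ge1-q>1/2$ and dimension at least $D/(D-1)$. As $L\to\infty$ we have $D\to2$, which proves the theorem. Each of these triangulations satisfies~\eqref{BS}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sub}]
Let $G_0$ be a path with two edges. Obtain $G_{j+1}$ from $H$ by replacing every marked edge with a copy of $G_j$, whose terminals are identified with the ends of that edge. For $j\ge1$, the plane graph $G_j$ is simple and $2$-connected. Its inner degrees are at most the maximal load.

For $n\ge3$ define a triangulated disc $D_n$ as follows. Take the grid $(\mathbb Z/n)\times\{0,\dots,n\}$ and add parallel diagonals. Close row $n$ with a zigzag triangulation of the $n$-gon. Row $0$ is the boundary. This disc has at most $3n^2$ triangles. Its interior degrees are at most $6$, and each boundary vertex has two edges into the interior.

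Fill each bounded face of $G_j$ with the disc of the same boundary length, and call the result $T_j$. Regard $T_j$ as the part of $T_{j+1}$ which replaces $e_0$. Then $T_j$ lies in the interior of $T_{j+2}$. So $T=\bigcup_jT_j$ is a plane triangulation, and it has the stated degree bound. We call $\bigcup_jG_j$ its \emph{skeleton}.

\medskip\noindent\emph{Percolation.}
We have $\phi_q(G_0)=q\ge x$ and $\phi_q(G_{j+1})=h(q,\phi_q(G_j))$. Hence $\phi_q(G_j)\ge x$ for all $j$.

In $G_{j+1}$, consider the event that the vertices of the outer cycle of $H$ are blue and that every copy of $G_j$ along this cycle is crossed in blue. Its probability is bounded below independently of $j$. On this event a blue cycle surrounds $T_{j-1}$. For even $j$, these events depend on disjoint sets of vertices, so infinitely many of them occur almost surely. Thus $p_c(T)\ge1-q$.

\medskip\noindent\emph{Isoperimetry.}
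We show that a cycle of length $\ell$ encloses at most $C\ell^D$ triangles. Note that $D>2$. Constants may depend on $H$.

First take a cycle in the skeleton. By (b) and induction, the terminals of $G_j$ are at distance at least $L^j$ in $G_j$, and its two outer paths have length at most $CL^j$. So the faces of $G_j$ which come from faces of $H$ have length at most $CL^j$. The number $t_j$ of triangles in $T_j$ therefore satisfies $t_j\le Nt_{j-1}+CL^{2j}$, and (c) gives $t_j\le CN^j$.

Consider the smallest copy in the hierarchy which contains the cycle, say a copy of $G_j$. The cycle projects to a cycle of $H$, which has a marked edge by (a). So it traverses a copy of $G_{j-1}$, and $\ell\ge L^{j-1}$. It encloses at most $t_j\le C\ell^D$ triangles.

Next take a cycle in some $D_n$, and let $A$ be the set of vertices strictly inside it. If $\ell\ge n$, then $|A|\le n^2\le\ell^2$. Suppose that $\ell<n$. Every column meeting $A$ meets the cycle, because it reaches the boundary. Hence $A$ meets at most $\ell$ columns and contains no complete row. So every row meeting $A$ also meets the cycle, and again $|A|\le\ell^2$. The cycle encloses $2|A|+\ell-2\le3\ell^2$ triangles.

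Finally, take any other cycle. A path in $D_n$ between boundary vertices is at least as long as the shorter boundary arc between them: either it reaches row $n$, or it can be projected to row $0$. Replace each excursion of the cycle into a disc by this arc. Modulo $2$, the cycle is now a sum of cycles in single discs, of total length at most $2\ell$, and cycles in the skeleton, of total length at most $\ell$. Sets of enclosed triangles also add modulo $2$, so the bound $C\ell^D$ follows.

Now let $A$ be any finite set of vertices, and let $S$ be the set of triangles meeting $A$. The even subgraph $\partial S$ has all its vertices in $\partial A$. Decomposing it into cycles gives
\[
|A|\le3|S|\le C|\partial S|^D\le C'|\partial A|^D . \qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{th:deg}}\label{sec:deg}

\begin{proof}[Proof of the lower bound]
Let $q=\sqrt{18/\Delta}\le1/2$ and $k=\lceil\Delta/9\rceil$, so that $kq^2\ge2$. Take two complete $k$-ary trees of depth $n$, with plain edges and roots $a$ and $b$, drawn as mirror images. Join each leaf to its mirror image by a path of two marked edges. This is a pattern with $L=2$ and maximal load $2k$.

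The mirror pairs which are joined to their respective roots by blue paths in the trees form a Galton--Watson process with offspring law $\mathrm{Bin}(k,q^2)$. Its generating function at $1/3$ is at most $e^{-4/3}<1/3$. So it survives with probability at least $2/3$, and on survival its generation sizes tend to infinity.

When $x=q$, each pair of leaves is linked independently with probability $q^3$. Hence $h(q,q)\ge1/2\ge q$ for large $n$. Lemma~\ref{lem:sub} gives a triangulation which satisfies~\eqref{BS}, has degrees at most $6k\le\Delta$, and has $p_c\ge1-q$.
\end{proof}

\begin{proof}[Proof of the upper bound]
We use the orientation argument of Hayes (2006). A finite simple planar graph is a union of three forests, so it has an orientation with out-degrees at most $3$. For a finitely supported function $g$ on $T$, apply this to the subgraph induced on the support of $g$:
\[
2\sum_{u\to v}|g(u)g(v)|\le\sum_{u\to v}\Big(\sqrt{\Delta/3}\,g(u)^2+\sqrt{3/\Delta}\,g(v)^2\Big)\le\sqrt{12\Delta}\,\sum_vg(v)^2 .
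\]
The adjacency operator of $T$ thus has norm at most $\sqrt{12\Delta}$. In particular, each vertex lies on at most $(12\Delta)^{\ell/2}$ cycles of length $\ell$.

Fix a ray starting at a vertex $v_0$. By~\eqref{BS}, a cycle of length $\ell$ surrounding $v_0$ encloses at most $e^{o(\ell)}$ vertices, so it meets the ray within its first $e^{o(\ell)}$ vertices. The expected number of blue cycles surrounding $v_0$ is therefore at most
\[
\sum_\ell e^{o(\ell)}\big(q\sqrt{12\Delta}\big)^\ell .
\]
This is finite for $q<1/\sqrt{12\Delta}$, and then red percolates by duality.
\end{proof}

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Angel, O., Benjamini, I. and Horesh, N. (2018). An isoperimetric inequality for planar triangulations. \emph{Discrete Comput. Geom.} 59.
\item Benjamini, I. (2015). Percolation and coarse conformal uniformization. arXiv:1510.05196.
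\item Benjamini, I. and Schramm, O. (1996). Percolation beyond $\mathbb Z^d$, many questions and a few answers. \emph{Electron. Commun. Probab.} 1, 71--82.
\item Brooks, R. L., Smith, C. A. B., Stone, A. H. and Tutte, W. T. (1940). The dissection of rectangles into squares. \emph{Duke Math. J.} 7, 312--340.
\item Duminil-Copin, H., Raoufi, A. and Tassion, V. (2019). Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189, 75--99.
\item Georgakopoulos, A. and Panagiotis, C. (2018). Analyticity results in Bernoulli percolation. arXiv:1811.07404.
\item Ghosh, P. P. and Roy, R. (2018). Criticality and covered area fraction in confetti and Voronoi percolation. arXiv preprint.
\item Glazman, A., Harel, M. and Zelesko, N. (2025). Planar percolation and the loop $O(n)$ model. arXiv:2508.20917.
\item Haslegrave, J. and Panagiotis, C. (2019). Site percolation and isoperimetric inequalities for plane graphs. arXiv:1905.09723.
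\item Hayes, T. P. (2006). A simple condition implying rapid mixing of single-site dynamics on spin systems. \emph{Proc. 47th FOCS}.
\item Khristoforov, M. and Smirnov, S. (2021). Percolation and $O(1)$ loop model. arXiv:2111.15612.
\item Koskela, P. and Rohde, S. (1997). Hausdorff dimension and mean porosity. \emph{Math. Ann.} 309, 593--609.
\item Kozma, G. (2007). Percolation, perimetry, planarity. \emph{Rev. Mat. Iberoam.} 23, 671--676.
\item Meester, R., Roy, R. and Sarkar, A. (1994). Nonuniversality and continuity of the critical covered volume fraction in continuum percolation. \emph{J. Stat. Phys.} 75, 123--134.
\item Moore, E. F. and Shannon, C. E. (1956). Reliable circuits using less reliable relays. \emph{J. Franklin Inst.} 262.
\item O'Donnell, R., Saks, M., Schramm, O. and Servedio, R. (2005). Every decision tree has an influential variable. \emph{Proc. 46th FOCS}.
\item OpenAI (2026). Cardy's formula for critical Poisson--Voronoi percolation. Preprint, github.com/openai/math.
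\item Peled, R. (2020). On the site percolation threshold of circle packings and planar graphs. arXiv:2001.10855.
\item Smirnov, S. (2001). Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. \emph{C. R. Acad. Sci. Paris S\'er. I} 333, 239--244.
\end{list}}

\end{document}
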